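# The growth rate of r(s, Cs): a superexponential improvement on Erdős–Szekeres and a matching construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that

$$r(s,k)=\left(\frac{x}{(\log x)^{1+o(1)}}\right)^{s}\qquad\text{as } x=k/s\to\infty,$$

uniformly for $s\ge(\log k)^4$. In particular, the exponential growth rate of $r(s,Cs)$ is $C/(\log C)^{1+o(1)}$. Both bounds are new.

## 1. Introduction

The Ramsey number $r(s,k)$ is the least $n$ such that every graph on $n$ vertices has a clique of size $s$ or an independent set of size $k$. A central problem is to determine its exponential growth when $s$ and $k$ are proportional. Put

$$\rho_-(C)=\liminf_{s\to\infty}r(s,\lceil Cs\rceil)^{1/s},\qquad \rho_+(C)=\limsup_{s\to\infty}r(s,\lceil Cs\rceil)^{1/s}.$$

**Previous lower bounds.** Ma, Shen and Xie [1] gave the first exponential improvement on Erdős's 1947 bound, for every $C>1$. Their result was simplified and sharpened in [2, 3]. For large $C$, these lower bounds on $\rho_-(C)$ have order $\sqrt{C/\log C}$. Bradač [4] then used a construction over finite fields to prove $\rho_-(C)\ge C^{1-o(1)}$.

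**Previous upper bounds.** The Erdős–Szekeres bound $r(s+1,k+1)\le\binom{s+k}{s}$ gives $\rho_+(C)=O(C)$. Campos, Griffiths, Morris and Sahasrabudhe [5] improved it by a factor $e^{-\delta s}$; see [6, 7] for refinements and the survey [8]. To my knowledge, no bound $\rho_+(C)=o(C)$ was known.

**Fixed $s$.** Ajtai, Komlós and Szemerédi [9] proved $r(s,k)=O_s(k^{s-1}/\log^{s-2}k)$. Bradač [4] proved a lower bound with logarithmic exponent $2s-4$, and OpenAI [10] improved this exponent to $s-2+o(1)$ for $s\ge5$. These sharp results do not reach the proportional regime. The method of [9] improves on Erdős–Szekeres only for $s=O(\log k)$, and [10] works in fixed dimension.

We determine the logarithmic exponent in the proportional regime and well beyond it.

**Theorem 1.** There is an absolute constant $K$ such that, whenever $x=k/s\ge K$ and $s\ge(\log k)^4$,

$$\frac{x}{\log x}\,e^{-K\sqrt{\log\log x}}\ \le\ r(s,k)^{1/s}\ \le\ K\,\frac{x\log\log x}{\log x}.$$

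Consequently $\rho_\pm(C)=C/(\log C)^{1+o(1)}$ as $C\to\infty$. In the range of the theorem,

$$r(s,k)=\binom{s+k}{s}\big(\log (k/s)\big)^{-(1+o(1))s}\qquad(k/s\to\infty).$$

So the Erdős–Szekeres bound is too large by a factor superexponential in $s$, and we find the logarithm of that factor asymptotically. The theorem concerns large ratios $k/s$; it does not improve the bounds for the diagonal number $r(s,s)$.

**Methods and credit.** The upper bound is elementary. It develops the exchange argument of Erdős and Szemerédi [11], using dependent random choice, a book-building step inspired by [5, 6], and a spread decomposition as in [12]. The main new idea is that a second moment over vertices *avoiding* most of an independent set can be expanded in common *neighbourhoods* of small sets.

The lower bound uses Bradač's graph. Its overall scheme, repeated descriptions organised along a binary tree, follows [10] and builds on the counting method of Alon and Rödl [13]. We replace the fixed-dimensional geometry of [10] by a dimension-free container lemma derived from the polynomial Freiman–Ruzsa theorem. A related use of additive structure for biased inner products appears in [14].

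Logarithms are natural unless a base is shown, and implied constants are absolute. Notation is local to each section.

## 2. The upper bound

Write $\omega(G)$ and $\alpha(G)$ for the clique and independence numbers, and $N(T)$ for the common neighbourhood of a vertex set $T$. Let $e(X)$ count the *ordered* adjacent pairs in $X$. For probability measures $\mu,\nu$ on the vertices, $d(\mu,\nu)$ is the probability that independent samples from $\mu$ and $\nu$ are adjacent.

**Proposition 2.** Let $q$ be sufficiently large, $\ell=\log q$, and $s\ge\ell^3$ an integer. Suppose $G$ has $n\ge q^s$ vertices, $\omega(G)\le s$, and

$$|N(T)|\le nq^{-|T|}\quad\text{for every clique }T.\tag{1}$$

Then $\alpha(G)>qs\ell/(20\log\ell)$.

**Deduction of the upper bound in Theorem 1.** Let $Q(y)=40y\log\log y/\log y$. For large $y$, the function $Q$ is increasing, $Q(y)\le y$, and

$$\frac{Q(y)\log Q(y)}{20\log\log Q(y)}\ge y.$$

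Fix $k$. Put $q_j=Q(k/j)$, $j_0=\lceil\log^3k\rceil$ and $F(j)=(k+1)^{j_0}q_1\cdots q_j$. We claim that, for $0\le j\le s$, every graph with $\omega\le j$ and $\alpha\le k$ has fewer than $F(j)$ vertices.

For $j\le j_0$ this follows from Erdős–Szekeres. Let $j>j_0$, and suppose such a graph has $n\ge F(j)\ge q_j^j$ vertices. By induction, every nonempty clique $T$ satisfies

$$|N(T)|<F(j-|T|)\le nq_j^{-|T|}.$$

Proposition 2 gives $\alpha>k$, a contradiction. This proves the claim.

Finally, $q_j\le(s/j)Q(x)$, and $(k+1)^{j_0}\le e^{2s}$ because $s\ge\log^4k$. Hence $F(s)\le(e^3Q(x))^s$. ∎

### 2.1 A multipartite Erdős–Szemerédi lemma

**Lemma 3.** Let $\omega(G)\le s$, let $L,m$ be positive integers, and let $0<p\le1/(16L)$. Put

$$M=8Lm\,2^{s+m}p^{-8pLm}.$$

Let $\mu_1,\dots,\mu_L$ be probability measures on $V(G)$ whose point masses are all at most $1/M$, with $\sum_{i\ne j}d(\mu_i,\mu_j)\le pL^2$. Then the union of their supports contains an independent set of size greater than $Lm/8$.

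*Proof.* Let $U_i$ consist of the vertices $x$ in the support of $\mu_i$ with $\sum_{j\ne i}\mu_j(N(x))\le4pL$. By Markov's inequality, $\sum_i(1-\mu_i(U_i))\le L/4$. So $\mu_i(U_i)\ge1/2$ for at least $L/2$ indices.

Choose disjoint sets $I_i\subseteq U_i$ with $|I_i|\le m$ whose union $I$ is independent and as large as possible. Suppose $|I|\le Lm/8$. Then at least $L/4$ indices $j$ satisfy both $\mu_j(U_j)\ge1/2$ and $|I_j|<m/2$. Moreover,

$$\sum_j\mathbb E_{y\sim\mu_j}|N(y)\cap(I\setminus I_j)|\le4pL|I|\le pL^2m/2.$$

For one of those indices $j$, the summand is therefore at most $2pLm$.

Call $N(y)\cap(I\setminus I_j)$ the trace of $y$. The vertices of $U_j$ whose trace has size at most $8pLm\le m/2$ have $\mu_j$-measure at least $1/4$. Thus at least $M/8$ of them lie outside $I$. They have at most $(e/8p)^{8pLm}\le p^{-8pLm}$ different traces, so $2^{s+m}$ of them share a trace.

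By Erdős–Szekeres, these vertices contain an independent set of size $m$. Replace $I_j$ by this set, and delete the common trace from the other $I_i$. This enlarges $I$, a contradiction. ∎

### 2.2 Proof of Proposition 2

Put $k=qs\ell/(20\log\ell)$ and suppose that $\alpha(G)\le k$.

**Step 1. Every set $X$ with $|X|\ge q^{s/4}$ satisfies $e(X)\ge q^{-3}|X|^2$.**

Otherwise apply Lemma 3 with every $\mu_i$ uniform on $X$, and with $p=q^{-3}$, $L=\lceil q^2\rceil$, $m=s$. Here $\log M=O(s)$, so $M\le|X|$. We obtain an independent set of size at least $q^2s/8>k$.

**Step 2. Let $t=\lfloor s/(20\ell)\rfloor$ and $\gamma=e^3/q$. Every set $U$ with $|U|\ge ne^{-t}$ satisfies $e(U)\le\gamma|U|^2$.**

Suppose $U$ is a counterexample. Put $j=\lceil5t\ell\rceil\le s/4+1$, and define

$$d_Y(x)=\frac{|N(x)\cap Y|}{|Y|},\qquad \Phi(X,Y)=\sum_{x\in X}d_Y(x)^j.$$

For $i=0,\dots,t$ we construct a clique $T$ of size $i$ and sets $X,Y\subseteq U\cap N(T)$ with

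$$|Y|\ge(\gamma/e)^i|U|,\qquad \Phi(X,Y)\ge q^{-4i}\gamma^j|U|.\tag{2}$$

For $i=0$, take $X=Y=U$ and use Jensen's inequality.

Suppose (2) holds for some $i<t$. Let $X'=\{x\in X:d_Y(x)\ge\gamma/e\}$. The other vertices contribute at most $e^{-j}\gamma^j|U|\le\Phi(X,Y)/2$. Therefore

$$\Phi':=\Phi(X',Y)\ge\Phi(X,Y)/2\ge\tfrac12q^{s-4t-j}e^{-t}\ge q^{s/2}.$$

Sample $j$ vertices of $Y$ independently and uniformly, and let $Z$ be their common neighbourhood in $X'$. Then $\mathbb E|Z|=\Phi'$. Step 1 gives $e(Z)\ge q^{-3}(|Z|^2-q^{s/2})$ for every outcome. Hence

$$\sum_{v\in X'}d_Y(v)^j\,\Phi\big(X'\cap N(v),\,Y\cap N(v)\big)=\mathbb E\,e(Z)\ge\tfrac12q^{-3}\Phi'^2.$$

So some $v\in X'$ satisfies

$$\Phi(X'\cap N(v),Y\cap N(v))\ge\tfrac12 q^{-3}\Phi'\ge q^{-4}\Phi(X,Y).$$

Adding $v$ to $T$ gives (2) for $i+1$.

At $i=t$ we have $|N(T)|\ge(e^2/q)^tne^{-t}>nq^{-t}$, contradicting (1).

**Step 3. Decomposing neighbourhoods in a maximum independent set.**

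Fix a maximum independent set $I$ and write $\sigma(x)=N(x)\cap I$. Put

$$h=\frac{2k}{q}=\frac{s\ell}{10\log\ell}.$$

By (1), all degrees are at most $n/q$. So at least $n/3$ vertices outside $I$ satisfy $|\sigma(x)|\le h$. We group these vertices into classes.

While the set $X$ of ungrouped vertices has size at least $n/6$, choose $S\subseteq I$ to maximise

$$\ell^{8|S|}\,|\{x\in X:S\subseteq\sigma(x)\}|.$$

Make $P=\{x\in X:S\subseteq\sigma(x)\}$ a class with *core* $S$, and put $\tau(x)=\sigma(x)\setminus S$ for $x\in P$. Comparison with $S=\varnothing$ shows that $P$ is nonempty and that

$$|S|\le h,\qquad |P|\ge\ell^{-8h}n/6.\tag{3}$$

By maximality, for each $T\subseteq I$ at most $\ell^{-8|T|}|P|$ vertices of $P$ satisfy $T\subseteq\tau(x)$.

Let $V_1$ be the union of the classes, and put $U_T=\{x\in V_1:T\subseteq\tau(x)\}$. Then

$$|V_1|\ge n/6,\qquad |U_T|\le\ell^{-8|T|}n.\tag{4}$$

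**Step 4. Avoiding most of $I$ while keeping the density low.**

Let $R\subseteq I$ contain each element independently with probability $1/\ell$. For $x\in V_1$ put

$$w(x)=\ell^{|\tau(x)|}\mathbf 1[\tau(x)\subseteq R].$$

Let $W=\sum_xw(x)$, and let $H=\sum w(x)w(y)$, summed over ordered adjacent pairs in $V_1$. The key identity is

$$\mathbb E\,w(x)w(y)=\ell^{|\tau(x)\cap\tau(y)|}=\sum_{T\subseteq\tau(x)\cap\tau(y)}(\ell-1)^{|T|}.$$

It gives

$$\mathbb EW^2=\sum_T(\ell-1)^{|T|}|U_T|^2\ge\frac{n^2}{36},\qquad \mathbb EH=\sum_T(\ell-1)^{|T|}e(U_T).$$

By Step 2, the terms of $\mathbb EH$ with $|U_T|\ge ne^{-t}$ sum to at most $\gamma\,\mathbb EW^2$. For every other term, (4) gives $|U_T|\le ne^{-t/2}\ell^{-4|T|}$. These other terms therefore sum to at most

$$ne^{-t/2}\sum_T\ell^{-3|T|}|U_T|\le n^2e^{-t/2}(1+\ell^{-3})^h\le n^2e^{-t/4}\le\frac{n^2}{36q}.$$

Here we used $h\le s\ell$ and $s\ge\ell^3$. Hence $\mathbb EH\le(22/q)\,\mathbb EW^2$.

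Conditioning on $\tau(x)\cup\tau(y)\subseteq R$ also shows that

$$\mathbb E\big[|R|W^2\big]\le(k/\ell+2h)\,\mathbb EW^2\le(2k/\ell)\,\mathbb EW^2.$$

Now reweight the law of $R$ by $W^2/\mathbb EW^2$. Under this law, each of the three inequalities

$$H\le\frac{88}{q}W^2,\qquad |R|\le\frac{8k}{\ell},\qquad W\ge\frac n{12}\tag{5}$$

fails with probability at most $1/4$. Fix an $R$ satisfying all three.

**Step 5. Enlarging $I$.**

Discard the classes $P$ with $w(P)<|P|/24$. Their total weight is at most $n/24\le W/2$. Normalise the remaining weights to a probability measure $\mu$. By (5),

$$d(\mu,\mu)\le p:=352/q.$$

Put $L=\lceil q/\ell\rceil$ and $m=\lceil48h\rceil$. Choose $L$ classes independently, choosing $P$ with probability $\mu(P)$, and let $\mu_i$ be $\mu$ conditioned on the $i$th chosen class. For $i\neq j$ we have $\mathbb E\,d(\mu_i,\mu_j)=d(\mu,\mu)$. So we can fix a choice with $\sum_{i\ne j}d(\mu_i,\mu_j)\le pL^2$.

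By (3), every point mass of every $\mu_i$ is at most

$$144\,\ell^{9h}/n\le144\,q^{-s/10}.$$

Also $pL\le704/\ell\le1/16$, so the parameter $M$ of Lemma 3 satisfies

$$\log M=O(s+m)=O(s\ell/\log\ell).$$

Thus Lemma 3 applies for large $q$. It gives an independent set $I'$ in the union of the supports, hence disjoint from $I$, with $|I'|>Lm/8\ge12k/\ell$.

Every vertex of $I$ with a neighbour in $I'$ lies in $R$ or in one of the $L$ chosen cores. There are at most $8k/\ell+Lh\le12k/\ell$ such vertices. Deleting them from $I$ and adding $I'$ gives a larger independent set. This contradiction proves Proposition 2. ∎

## 3. The lower bound

**Proposition 4.** Let $q$ be a sufficiently large power of $2$, $\ell=\log q$, and $s\ge\ell^3$ an integer. There is a graph with at least $(q/e^2)^s/4$ vertices, clique number at most $s$, and independence number less than $qs\ell\,e^{O(\sqrt{\log\ell})}$.

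**Deduction of the lower bound in Theorem 1.** Let $q$ be the largest power of $2$ not exceeding $(x/\log x)e^{-K_1\sqrt{\log\log x}}$, where $K_1$ is a large constant. Applying the proposition with $s-1$ in place of $s$ gives

$$r(s,k)\ge(q/e^2)^{s-1}/4\ge(q/e^4)^s.\qquad∎$$

### 3.1 The graph

Let $V=\mathbb F_q^s$ with the standard bilinear form, and put

$$n=q^s,\qquad P=ne^{2s},\qquad \Lambda=\log P=s(\ell+2).$$

Call elements of $V\times V$ *points*. Let $\Omega$ contain each point independently with probability $1/P$.

The vertices of the graph are the points $(a,b)\in\Omega$ with $\langle a,b\rangle\ne0$, in an arbitrary order. Join $(a,b)$ to a later vertex $(a',b')$ when $\langle a,b'\rangle=0$. This is a random sample of the construction in [4].

For a clique, the matrix $(\langle a_i,b_j\rangle)$ is triangular with nonzero diagonal. Its rank is at most $s$, so cliques have size at most $s$. By Chebyshev's inequality, there are at least $n^2/(4P)=(q/e^2)^s/4$ vertices with probability $1-o(1)$.

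It remains to bound the independence number. Put

$$t=\big\lceil\sqrt{\log_2(\ell+2)}\,\big\rceil,\qquad D=2^t,$$

and let $k$ be the least multiple of $(16D)^t$ that is at least $16^tD^3q\Lambda$. Then $k=qs\ell\,e^{O(\sqrt{\log\ell})}$. For large $q$,

$$\ell+2\le D^t\le\ell^2,\qquad (\log\ell)^2\le D,\qquad k\le qs\ell^2,\qquad \log k\le s/\ell.\tag{6}$$

We will show that, with probability $1-o(1)$, there is no independent set of size $k$.

### 3.2 Containers for sparse pairs

Call a pair $(A,B)$ of nonempty subsets of $V$ *sparse* if

- each $a\in A$ is orthogonal to at most $|B|/(32q)$ elements of $B$, and
- each $b\in B$ is orthogonal to at most $|A|/(32q)$ elements of $A$.

**Lemma 5.** Let $w:V\to[0,1]$ have total weight $W>0$. At most $4q^2n/W$ vectors $a$ satisfy $w(a^\perp)\le W/(2q)$. In particular, every sparse pair has $|A||B|\le4q^2n$.

*Proof.* Choose $a$ uniformly. The events $a\perp b$ and $a\perp b'$ are independent unless $b,b'$ are nonzero and proportional, in which case their covariance is at most $1/q$. So $w(a^\perp)$ has mean at least $W/q$ and variance at most $W$. Apply Chebyshev's inequality. ∎

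We use the following consequence of the Balog–Szemerédi–Gowers theorem [15] and the polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao [16].

**Fact.** Let $B_0\subseteq\mathbb F_2^N$ be nonempty and let $\kappa\ge2$. Suppose $b_1+b_2=b_3+b_4$ has at least $|B_0|^3/\kappa$ solutions in $B_0$. Then some coset $H$ of an additive subgroup satisfies $|H|\le|B_0|$ and $|H\cap B_0|\ge\kappa^{-O(1)}|B_0|$.

Indeed, the first theorem gives $B'\subseteq B_0$ with $|B'|\ge\kappa^{-O(1)}|B_0|$ and $|B'+B'|\le\kappa^{O(1)}|B'|$. The second covers $B'$ by $\kappa^{O(1)}$ cosets of a subgroup of size at most $|B'|$. The Fact applies to $V$ because $q$ is a power of $2$.

For an additive coset $H\subseteq V$ and a list $F$ of vectors, with repetitions allowed, define

$$w(b)=\mathbf 1_H(b)\,2^{-\#\{a\in F\,:\,a\perp b\}},\qquad \mathcal C(H,F)=\{a\in V:w(a^\perp)\le w(V)/(2q)\}.$$

**Lemma 6.** Let $u\ge\ell$, and let $(A,B)$ be sparse with $|A||B|\ge ne^{-u}$. Given any list of elements of $A$, there are a coset $H$ and a list $F$ of $O(qu)$ of its entries such that $\mathcal C(H,F)$ contains at least half of the entries and has size at most $e^{O(u)}|A|$.

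*Proof.* Let $B_0\subseteq B$ with $|B_0|\ge|B|/2$. Let $\chi:\mathbb F_q\to\{\pm1\}$ be a nontrivial additive character, and put $f(a)=\mathbb E_{b\in B_0}\chi(\langle a,b\rangle)$. For $a\in A$,

$$\sum_{\lambda\in\mathbb F_q^\times}f(\lambda a)=q\,\frac{|a^\perp\cap B_0|}{|B_0|}-1\le-\frac12.$$

By Hölder's inequality, $\sum_{\lambda\ne0}f(\lambda a)^4\ge1/(16q^3)$. Summing over $a\in A$ gives $\sum_{a\in V}f(a)^4\ge|A|/(16q^4)$. The number of solutions to $b_1+b_2=b_3+b_4$ in $B_0$ is therefore

$$\frac{|B_0|^4}{n}\sum_{a\in V}f(a)^4\ge e^{-O(u)}|B_0|^3.$$

Apply the Fact repeatedly, removing $H\cap B_0$ each time. We obtain disjoint pieces covering at least half of $B$. Each piece has size at least $e^{-O(u)}|B|$ and lies in a coset of size at most $|B|$.

Choose a piece with probability proportional to its size. For each $a\in A$, the expected fraction of the piece orthogonal to $a$ is at most $1/(16q)$. So there is a piece $B_*$, contained in such a coset $H$, for which this fraction is at most $1/(8q)$ for at least half of the entries. Call those entries good.

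Start with $F$ empty. While some good entry lies outside $\mathcal C(H,F)$, append it to $F$. Each step multiplies $w(V)$ by at most $1-1/(4q)$. By Jensen's inequality on $B_*$, at all times

$$|B_*|\,2^{-|F|/(8q)}\le w(V)\le|H|\,e^{-|F|/(4q)}.$$

Hence the process stops with $|F|\le8q\log(|H|/|B_*|)=O(qu)$ and $w(V)\ge e^{-O(u)}|B|$. Lemma 5 gives

$$|\mathcal C(H,F)|\le e^{O(u)}n/|B|\le e^{O(u)}|A|.\qquad∎$$

**Corollary 7.** In Lemma 6, suppose also that $u\ge s/\ell$ and that the list has at most $k$ entries. Then the whole list lies in a set of size at most $e^{O(u)}|A|$ determined by $O(\log\ell)$ cosets and $O(\log\ell)$ lists of $O(qu)$ entries each.

*Proof.* Apply the lemma $\lceil4\log_2\ell\rceil$ times, each time to the entries not yet covered. Add the remaining entries individually. By (6), there are at most $k/\ell^4\le qu$ of them. ∎

The same statements hold with $A$ and $B$ interchanged.

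### 3.3 A union bound for descriptions

A *record* is a finite sequence of symbols and distinct points, written according to a fixed rule. The earlier entries determine whether the record has ended. If it has not, they determine the type of the next entry and a finite set $Y$ containing it. The next entry has *cost*

- $\log|Y|$ if it is a symbol;
- $\max\{0,\log(|Y|/P)\}$ if it is a point.

**Lemma 8.** Suppose every record has total cost at most $M$ and determines a set $Z$ of at most $Pe^{-z}$ points, where $z>0$. With probability at least $1-e^{-M}$, the following holds for every record whose points all lie in $\Omega$: its set $Z$ contains fewer than $2M/z$ other points of $\Omega$.

*Proof.* Give each symbol weight $e^{-\text{cost}}$ and each point weight $e^{-\text{cost}}/P$. At every step, the possible next entries have total weight at most $1$. Hence

$$\sum_{\text{records}}P^{-\#\text{points}}\le e^M.$$

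For a fixed record, the probability that $Z$ contains at least $2M/z$ other points of $\Omega$ is at most $(|Z|/P)^{2M/z}\le e^{-2M}$. This event is independent of whether the recorded points lie in $\Omega$. Take a union bound. ∎

### 3.4 Refining chains

A *$(J,m)$-chain* is a sequence of $Jm$ distinct points $(a_i,b_i)$, divided into $J$ consecutive blocks of length $m$, with two properties.

1. $\langle a_i,b_j\rangle\ne0$ whenever $i<j$.
2. For each of the $J-1$ cuts between blocks, there is a sparse pair $(A,B)$ with $|A||B|\ge Pe^{-\Lambda/J}$ such that $A$ contains every $a_i$ before the cut and $B$ contains every $b_j$ after it.

**Lemma 9.** Let $J=D^i$ with $0\le i<t$. Suppose $16D$ divides $m$ and $D^3q\Lambda\le Jm\le k$. With probability at least $1-1/q$, if $\Omega$ contains a $(J,m)$-chain, then it contains a $(DJ,m/(16D))$-chain.

**Proof of Proposition 4, assuming Lemma 9.** An independent set of size $k$ is a $(1,k)$-chain. Each application of Lemma 9 divides the total length by $16$, so it can be applied $t$ times. Outside an event of probability at most $t/q$, such an independent set therefore yields a chain with $D^t$ blocks.

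By (6), any cut of that chain gives a sparse pair with

$$|A||B|\ge Pe^{-s}=ne^s>4q^2n.$$

This contradicts Lemma 5. ∎

**Proof of Lemma 9.** Put

$$u=\Lambda/J,\qquad J'=DJ,\qquad m'=m/(16D),\qquad v=\Lambda/J'=u/D.$$

By (6), $u\ge v\ge s/\ell\ge\log k$.

We assign a record to every $(J,m)$-chain in $V\times V$. To *name* a point of the chain, we record its position and then, if it has not appeared before, the point itself. The set $Y$ for that point is a rectangle already known to contain it. The length of each list is recorded too, at cost $O(\log k)$.

*Stage 1: a rectangle for each block.*

Consider the binary tree of dyadic intervals of blocks. Working down from the root, we give each interval $E$ a rectangle $X_E\times Y_E$ containing its points. The root receives $V\times V$.

Suppose $E$ has left half $E_0$ and right half $E_1$. Use the sparse pair at the cut between them. Apply Corollary 7 to the first coordinates in $E_0$ and to the second coordinates in $E_1$. This gives sets $A_E$ and $B_E$ containing those coordinates. By Lemma 5,

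$$|A_E||B_E|\le Pe^{C_0u}\tag{7}$$

for an absolute constant $C_0$. Record the required cosets, and name the required points inside $X_E\times Y_E$. Give $E_0$ and $E_1$, respectively, the rectangles

$$(X_E\cap A_E)\times Y_E\qquad\text{and}\qquad X_E\times(Y_E\cap B_E).$$

Let $\Delta(E)=\max\{0,\log(|X_E||Y_E|/P)\}$. Then

$$\Delta(E_0)+\Delta(E_1)\le\Delta(E)+C_0u.$$

If both terms on the left are positive, this follows from (7). Otherwise it holds because each child rectangle lies inside its parent. The root has $\Delta\le\Lambda$, so on every level of the tree

$$\sum_E\Delta(E)\le(C_0+1)\Lambda.\tag{8}$$

There are $O(\log\ell)$ levels, and each interval names $O(qu\log\ell)$ points. By (8), naming these points costs $O(qu\Lambda\log^2\ell)$ in total.

There are at most $n^{1+\log_2n}=e^{O(\Lambda^2)}$ additive cosets in $V$. The cosets therefore cost $O(J\Lambda^2\log\ell)=O(qu\Lambda\log\ell)$, since $J^2\le q$. By (6), Stage 1 costs $O(Dqu\Lambda)$ and names $O(Dq\Lambda)$ points.

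Keep the blocks with $\Delta\le2(C_0+1)u$. By (8), these are at least half of all blocks. If $E,E'$ are kept blocks and $E$ precedes or equals $E'$, then

$$|X_E||Y_{E'}|\le Pe^{O(u)}.\tag{9}$$

For $E\ne E'$, this follows from (7) at their lowest common ancestor.

*Stage 2: finer cuts.*

Divide the kept blocks into short blocks of length $m'$. Retain the first $8J'$ short blocks and discard the rest of the chain.

For each of the $8J'-1$ cuts between retained short blocks, run the following process. Start with $A$ equal to the union of the sets $X_E$ for blocks having a retained point before the cut. Start with $B$ equal to the corresponding union of the sets $Y_E$ after the cut. By (9), $|A||B|\le Pe^{O(u)}$.

While $|A||B|\ge Pe^{-v}$ and $(A,B)$ is not sparse, perform the first applicable step below.

1. If a retained point $(a,b)$ before the cut has $|a^\perp\cap B|>|B|/(32q)$, name it and delete $a^\perp$ from $B$.
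2. If a retained point $(a,b)$ after the cut has $|b^\perp\cap A|>|A|/(32q)$, name it and delete $b^\perp$ from $A$.
3. Otherwise, delete from $A$ or $B$ the first element, in a fixed order, that violates the definition of a sparse pair.

Throughout, $A$ contains all retained first coordinates before the cut, and $B$ contains all retained second coordinates after it. For steps 1 and 2 this follows from property 1 of a chain. For step 3 it follows because the first two steps do not apply.

The list of named points determines the whole run. To reconstruct it, perform step 3 until the next named point satisfies its inequality, and then use that point. When the list is exhausted, perform step 3 until the process stops.

Each use of step 1 or 2 multiplies $|A||B|$ by at most $1-1/(32q)$. So each cut names $O(qu)$ points. Each costs $O(u)$, using the rectangle of its kept block.

Both stages together therefore cost at most $M=C_1Dqu\Lambda$, for an absolute constant $C_1\ge1$, and name $O(Dq\Lambda)$ points.

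*Stage 3: a finer chain or an overfull set.*

Call a cut *successful* if its process ends with a sparse pair satisfying $|A||B|\ge Pe^{-v}$.

Suppose at least $J'-1$ cuts are successful, and choose $J'-1$ of them. Take the short block just before each chosen cut, together with the short block just after the last one. These blocks form a $(J',m')$-chain, as required. For such records set $Z=\varnothing$.

Otherwise, at least $7J'+1$ cuts end with $|A||B|<Pe^{-v}$. List their final pairs in order as $(A_0,B_0),\dots,(A_g,B_g)$, where $g\ge7J'$. Replace each $A_j$ by $A_j\cap A_{j+1}\cap\dots\cap A_g$. The new sets are nested and still contain all retained first coordinates before their cuts.

At most $2\log n/v\le2J'$ indices $j\ge1$ satisfy $|A_j|>e^{v/2}|A_{j-1}|$. For every other $j\geq 1$, the rectangle $A_j\times B_{j-1}$ has size at most $Pe^{-v/2}$. It contains all retained points between the two corresponding cuts, and there are at least $m'$ of these.

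Let $Z$ be the union of these rectangles. It is determined by the record, and

$$|Z|\le8J'Pe^{-v/2}\le Pe^{-v/4}.$$

The number of chain points in $Z$ is at least

$$5J'm'=\tfrac5{16}Jm\ge\tfrac5{16}D^3q\Lambda.\tag{10}$$

Apply Lemma 8 with $z=v/4$. With probability at least $1-e^{-M}\ge1-1/q$, every record of a chain in $\Omega$ satisfies

$$|Z\cap\Omega|\le8M/v+O(Dq\Lambda)=O(D^2q\Lambda).$$

For large $q$ this is incompatible with (10). On this event, every $(J,m)$-chain in $\Omega$ has at least $J'-1$ successful cuts and so contains a $(J',m')$-chain. ∎

This completes the proof of Theorem 1.
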